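# The Dyon Spectrum Required by S-Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove Sen's conjecture for all magnetic and electric charges. The reduced moduli space of $SU(2)$ monopoles carries exactly one normalizable harmonic form when the charges are coprime, and none when they have a common factor. In the second case a Hardy inequality also excludes zero-energy resonances. No compactification of the moduli space is assumed.

## 1. Introduction

Supersymmetry alone might explain why the BPS mass formula and the charge lattice are duality invariant. In §2.1 of ref. [1], Polchinski therefore singled out the degeneracies of BPS states as a sharper test of $S$-duality. The evidence he could cite was one monopole bound state. Here I complete that test for $SU(2)$ monopoles.

In $N=4$ Yang–Mills theory, $SL(2,\mathbb Z)$ predicts one short multiplet for each coprime pair of magnetic and electric charges $(k,\ell)$, and none for any other pair. Sen [2] translated this into geometry. The moduli space of framed monopoles of charge $k\ge1$ is

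$$M_k=\mathbb R^3\times (S^1\times \tilde X_k)/\mathbb Z_k .$$

Put $X_k=\tilde X_k/\mathbb Z_k$, of dimension $4k-4$. The $\ell$-th character of $\mathbb Z_k$ defines a flat line bundle on $X_k$, and the wavefunctions below are forms with values in this bundle. Multiplets correspond to the spaces $\mathcal H^p_{k,\ell}$ of $L^2$ harmonic $p$-forms. *I will prove that for all $k$ and $\ell$,*

$$\dim\mathcal H^p_{k,\ell}=\begin{cases}1,& p=2k-2\ \text{ and }\ \gcd(k,\ell)=1,\\ 0,&\text{otherwise.}\end{cases}\tag{1}$$

The following parts of (1) were known.

- For $k=2$, Sen constructed the form [2], and Hitchin showed that there are no others [3].
- Segal and Selby proved existence for all coprime charges [4]; see also ref. [5].
- Hitchin proved vanishing outside the middle degree [3].
- Fritzsch, Kottke and Singer obtained uniqueness for coprime charges [6], and Kottke and Rochon obtained all of (1) for $k=3$ [7].

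The last two results are the closest to this paper. Both depend on a compactification announced in ref. [6], whose proof was deferred to a sequel that, to my knowledge, has not appeared. Even granting that compactification, the non-coprime case was open for $k\ge4$.

Write $g=\gcd(k,\ell)$, $\kappa=k/g$ and $D=d+d^*$. The result is somewhat stronger than (1):

**(A)** *If $g=1$, the kernel of $D$ is one-dimensional and lies in degree $2k-2$, and zero is isolated in the spectrum.*

**(B)** *If $g>1$, every compactly supported form satisfies*

$$\|\psi/\delta\|\le C\|D\psi\| .\tag{2}$$

Here $\delta$, defined in §2.5, is roughly the radius of the smallest ball containing more than $\kappa$ monopoles. It is bounded below and $X_k$ is complete, so (2) excludes $L^2$ harmonic forms.

The difficulty for $g>1$ is that a dyon can separate into $g$ dyons of magnetic charge $\kappa$ at no cost in energy. I will place the system in a weak harmonic trap, where the ground states are counted by ordinary cohomology. A harmonic form invisible to cohomology would need a partner of anomalously small energy in degree $2k-3$. That partner would consist of $g$ free identical dyons, and these have no ground state of that degree.

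Several ideas are borrowed. The gap produced by relative phases is due to Segal and Selby [4]. The trap is Witten's deformation [8], applied to other threshold problems in ref. [9]. Free identical particles describe the continuum in the index calculations of ref. [10]. The localization arguments come from many-body theory [11], and estimates of the type (22) from ref. [12]. Finer descriptions of parts of the cluster region are given in ref. [13].

## 2. Derivation of the Spectrum

### 2.1 Monopole Fields

Normalize $|\Phi|^2=-\frac12\operatorname{tr}\Phi^2\to1$ at infinity. Spatial points are $y$, with indices $i=1,2,3$, and $\Delta=\partial_i\partial_i$. Put $\nabla_4=[\Phi,\cdot\,]$ and $\nabla^*\nabla=-\nabla_\mu\nabla_\mu$, where $\mu=1,\dots,4$. The matrices

$$(I_aw)_i=\delta_{ai}w_4-\epsilon_{aij}w_j,\qquad (I_aw)_4=-w_a\tag{3}$$

obey the quaternion relations, and the Bogomolny equations are $I_a^{\mu\nu}F_{\mu\nu}=0$. The letters $c,C$ denote positive constants independent of the monopole. I use five published results.

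**(I)** [14] $M_k$ is a complete hyperkähler quotient. Its tangent vectors are the $L^2$ solutions of

$$\nabla_\mu w_\mu=\nabla_\mu(I_aw)_\mu=0,\tag{4}$$

with squared norm $(2\pi)^{-1}\int|w|^2$. The only pure gauge solutions are the multiples of $\nabla\Phi$, which generates the $S^1$ and has squared norm $k$. The $I_a\nabla\Phi$ generate translations.

**(II)** [14, Prop. 3.8], [15] Every sequence in $M_k$ has a subsequence which splits into clusters. That is, there are points $p_1,\dots,p_s$ with diverging separations, around which the fields converge smoothly on compact sets, modulo gauge. The limits are monopoles of charges $k_j\ge1$ with $\sum k_j=k$. I suppress the index of sequences.

**(III)** [14, 16] Let $z=y^1+iy^2$. The doublet equations $(\nabla_3-i\Phi)v=\nabla_{\bar z}v=0$ have a solution with $|v_+|\sim (y^3)^{k/2}e^{-y^3}$ as $y^3\to\infty$, whose constant phase is fixed by the framing. Locally in $z$, choose a solution $v_1$ with $\det(v_+,v_1)=1$, and write a nonvanishing solution decaying at $y^3=-\infty$ as $u_0v_++u_1v_1$. The sum of the principal parts of $u_0/u_1$ identifies $(M_k,I_3)$ biholomorphically with the rational functions of degree $k$ vanishing at infinity. The group $\mathbb R^3\times S^1$ acts by translating $z$ and multiplying by constants.

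**(IV)** [4] The ordinary cohomology of $X_k$, with coefficients in our line bundle, is

$$H^p=\mathbb C\quad\text{for }p=2(k-g),\qquad H^p=0\quad\text{otherwise}.\tag{5}$$

For $g=1$ there is a nonzero $L^2$ harmonic form.

**(V)** [3] A Kähler form on $X_k$ can be written $\omega=d\eta$, with $\eta$ growing at most linearly in the distance. All $L^2$ harmonic forms have degree $2k-2$.

I also need uniform decay estimates. These are of a standard kind [15] and are quickly derived. Let

$$Z=\{|\Phi|\le\tfrac12\},\qquad \rho=1+\operatorname{dist}(\cdot,Z),$$

and call a field *localized* if it is bounded by $Ce^{-c\rho}$. The clusters in (II) carry all the energy, and $1-|\Phi|^2$ is the Newtonian potential of $2|\nabla\Phi|^2$. With small-energy regularity, this shows that $Z$ lies in $k$ balls of bounded radius. It also shows that $F$ and its derivatives are bounded, and that $|F|+1-|\Phi|\to0$ uniformly as $\rho\to\infty$.

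For a unit tangent vector $w$, (4) expresses $\nabla^*\nabla w$ as a sum of commutators $[F,w]$. So $w$ and its derivatives are bounded. Outside $Z$, the field $v=[\Phi,w]$ obeys

$$|\nabla^*\nabla v|\le C|F|(|v|+|\nabla v|)+C|[\Phi,F]|\,(|w|+|\nabla w|),\tag{6}$$

$$\tfrac12\Delta|v|^2=|\nabla_iv|^2+4|\Phi|^2|v|^2-\langle v,\nabla^*\nabla v\rangle .$$

First take $w$ proportional to $\nabla\Phi$. Then $\Delta|v|^2\ge|v|^2$ at large $\rho$, and comparison with a sum of decaying exponentials shows that $[\Phi,F]$ is localized. The same comparison now shows that $[\Phi,w]$ is localized for every $w$. Derivatives of these fields are localized by interpolation.

### 2.2 Moments of the Charge Density

Choose a smooth, convex, invariant function $h$ on $su(2)$ with $h(\Phi)=|\Phi|$ for $|\Phi|\ge\frac12$. Its gradient $\hat\Phi$ is parallel to $\Phi$ and has localized derivatives. A superscript $L$ denotes the inner product with $\hat\Phi$. Define

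$$\sigma=\frac1{2\pi}\Delta h(\Phi),\qquad \sigma[u]=\int u\,\sigma .$$

The density $\sigma$ is nonnegative and localized, with total mass $k$. By (II), every point of $Z$ has mass at least $\frac12$ within a bounded distance. Solving for $h(\Phi)$ gives $1-|\Phi|=O(\rho^{-1})$ and $\nabla|\Phi|=O(\rho^{-2})$.

By (4), both $\partial_iw^L_i$ and

$$J_a=\partial_i(I_aw^L)_i=(\nabla w^L_4-\operatorname{curl}w^L)_a=\langle\nabla_i\hat\Phi,(I_aw)_i\rangle\tag{7}$$

are localized. Thus $w^L$ solves a flat Dirac equation with localized source, and $|w|\le C\rho^{-2}$. The variation of $h(\Phi)$ is $w_4^L$, so

$$d\sigma[u](w)=-\frac1{2\pi}\int\nabla u\cdot J,\qquad |d\sigma[u]|\le C\sup|\nabla u| .\tag{8}$$

The basic estimate concerns the next derivative. *For smooth $u$ with bounded second derivatives, the Hessian on $M_k$ obeys*

$$|\operatorname{Hess}\sigma[u]|\le C\int|\nabla^2u|\,\rho^{-7/2}.\tag{9}$$

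To prove this, lift a geodesic horizontally to the space of fields. Its acceleration $\dot w$ is orthogonal to the solutions of (4), and differentiating (4) gives

$$\dot w=\sum_aI_a\nabla\xi_a,\qquad \nabla^*\nabla\xi_a=S_a:=-[w_\mu,(I_aw)_\mu],\tag{10}$$

with $\xi_a$ decaying at infinity. Being a commutator of tangent vectors, $S_a$ is localized. Kato's inequality bounds $\xi_a$ by $C/\rho$, and its derivatives are bounded. Hence $\Delta\xi_a^L$ is localized and $\nabla\xi_a^L=O(\rho^{-2})$.

Write (4) as $\tau_\mu^T\nabla_\mu w=0$, where the constant matrices satisfy $\tau_\mu\tau_\nu^T+\tau_\nu\tau_\mu^T=2\delta_{\mu\nu}$. Any two solutions then obey

$$2\langle\nabla_4w,w'\rangle=\partial_i\langle\tau_4^Tw,\tau_i^Tw'\rangle .$$

Taking $w'=I_aw$ shows that $\langle\Phi,S_a\rangle$ is the divergence of a field of size $O(\rho^{-4})$. Also,

$$\Delta\xi_a^L=\operatorname{div}\big(\nabla\xi_a^L-\langle\Phi,\nabla\xi_a\rangle+\langle\nabla\Phi,\xi_a\rangle\big)-\langle\Phi,S_a\rangle .$$

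Up to localized terms, the bracket is $(1-|\Phi|)\nabla\xi_a^L+\xi_a^L\nabla|\Phi|$. Therefore

$$\Delta\xi_a^L=\operatorname{div}R_a,\qquad |R_a|\le C\big(\rho^{-4}+\rho^{-1}|\nabla\xi_a^L|+\rho^{-2}|\xi_a^L|\big).\tag{11}$$

At first this gives $R_a=O(\rho^{-3})$. Now evaluate the Newtonian integral for $\xi_a^L$ at a point where $\rho=T$ is large. Insert a cutoff equal to one on $\rho\le T/4$ and zero on $\rho\ge T/2$; the omitted part is exponentially small. Integrating by parts and using $\int_{\rho\le T}\rho^{-3}\le C\log T$ gives

$$|\xi_a^L|\le CT^{-2}\log T,\qquad |\nabla\xi_a^L|\le CT^{-3}\log T .$$

A second use of (11) yields $|R_a|\le C\rho^{-7/2}$.

By (10), the derivative of $w^L$ along the geodesic is $\sum I_a\nabla\xi_a^L$ plus a localized field. So $\dot J_a$ is $-\Delta\xi_a^L$ plus the divergence of a localized field. Differentiating (8) and integrating by parts proves (9).

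The divergence theorem and (4) give $\int J_a=\int\langle\nabla\Phi,I_aw\rangle$. Hence $\bar y=\sigma[y]/k$ is the flat coordinate of the factor $\mathbb R^3$, with metric $k|d\bar y|^2$. I represent points of $X_k$ by monopoles with $\bar y=0$. The function $f=\frac12r^2:=\frac12\sigma[|y|^2]$ then satisfies

$$r\ge c,\qquad |df|\le Cr,\qquad|\operatorname{Hess}f|\le C.\tag{12}$$

### 2.3 Widely Separated Clusters

Fix a sequence as in (II). Call a second sequence *admissible* if each of its subsequences has a further subsequence converging, around every $p_j$, to a monopole of charge $k_j$. By (8) and (II), a sequence at bounded distance from an admissible one is admissible.

*Along a subsequence, the pointed space $X_k$ and its line bundle converge smoothly to*

$$Y=\Big(\prod_jM_{k_j}\Big)\Big/(\mathbb R^3\times S^1),\tag{13}$$

*with the line bundle of weight $\ell$. All admissible sequences stay at bounded distance from one another, and they converge to their cluster limits, suitably framed.*

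No relation among the separations is needed. Choose the $y^3$-axis away from the limiting directions of the $p_i-p_j$, and write $p_j=(z_j,p_j^3)$. On vertical lines at bounded distance from $p_j$ we then have $\rho\ge c|y^3-p_j^3|$. In this argument constants may depend on the admissible sequence.

Outside fixed large balls around the $p_j$,

$$|\Phi|=\Phi_0+O(\rho^{-2}),\qquad \Phi_0=1-\sum_j\frac{k_j}{2|y-p_j|}.\tag{14}$$

Indeed, the abelian magnetic field $B$ of the eigenline of $\Phi$ is divergence-free there, has fluxes $2\pi k_j$, and differs from $\nabla h(\Phi)$ by a localized field. Extend $B$ boundedly into the balls, with spherically symmetric divergence in each. Then $2\pi\sigma-\operatorname{div}B$ is the divergence of a localized field, which gives (14).

Along our vertical lines, the equation in (III) is diagonal with eigenvalues $\pm|\Phi|$, up to terms exponentially small in $|y^3-p_j^3|$. Its two lines of decaying solutions therefore converge to those of the $j$-th cluster. Integrating down from infinity and using (14) gives

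$$|v_+(z,p_j^3+T)|=\Lambda_j\,T^{k_j/2}e^{-T}\big(1+O(1/T)+o(1)\big)\tag{15}$$

for bounded $z-z_j$. Here $o(1)$ refers to the sequence at fixed $T$, and $\Lambda_j$ is determined by $\Phi_0$ alone. So $v_+/\Lambda_j$ subconverges to the normalized solution for that cluster, with some framing.

Consider rational functions whose poles, after a common translation, lie in groups of $k_j$ within $\frac1{10}\min_{i\ne i'}|z_i-z_{i'}|$ of $z_j$. Split such a function into the corresponding partial fractions $\mathcal R_j$, and define

$$\pi\Big(\sum_j\mathcal R_j\Big)=\big(\Lambda_j^2\,\mathcal R_j(z+z_j)\big)_j\in\prod_jM_{k_j}.$$

This map is injective, holomorphic and equivariant under $\mathbb R^3\times S^1$. By (15) and Hurwitz's theorem, an admissible sequence eventually lies in its domain and has precompact image. The limit points of the image are the cluster limits, with some framings.

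It remains to compare metrics. The curvature of $M_k$ is bounded, because the Gauss and O'Neill formulas express it through solutions of equations like (10). The coefficients of $\pi$ are bounded holomorphic functions on unit balls around an admissible sequence. Since $M_k$ is Ricci-flat, all their derivatives are bounded.

Unit tangent vectors $w$ subconverge around the $p_j$ to tangent vectors $w^j$ of the clusters. No norm is lost, because $|w|\le C\rho^{-2}$. Thus $w\mapsto(w^j)$ is in the limit an $I_3$-linear isometry, and it is onto by dimension.

By (10), the geodesic with parameter $\tau$ changes the fields by $\tau w+O(\tau^2)$, uniformly. Applying $\pi$ to this geodesic shows that $\lim d\pi(w)-(w^j)$ is pure gauge. By (I) it is a real combination of the $s$ phase rotations. This difference is $I_3$-linear in $w$, whereas $I_3$ takes phase rotations to translations. It must therefore vanish.

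So $\pi$ is asymptotically isometric, with bounds on all derivatives. By completeness, it maps the ball of radius $2L$ around the sequence over the ball of radius $L$ around the limit. Injectivity gives the statement about bounded distances, and equivariance gives (13).

In particular $X_k$ has bounded geometry and $r$ is proper. Along a divergent sequence, (8) gives $df=\sum k_j\,p_j\cdot d\bar y_j+o(r)$, where $\bar y_j$ is the centre of the $j$-th cluster. Hence $|dr|\to1$. The field $-\nabla r/|\nabla r|^2$ is bounded at large $r$, and by (12) so is its derivative. Its flow shows that distances from a base point are at most $Cr$. The flow also gives a homotopy of $X_k$ into a compact set which does not increase $r$ and has derivative $O(e^{Cr})$.

### 2.4 The Gap

Forms on $Y$ split into sectors with electric charges $\ell_j$, where $\sum\ell_j=\ell$. In each sector they are products of forms on the $X_{k_j}$, functions of the relative positions, and the $4(s-1)$ parallel one-forms of relative position and phase. In these terms

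$$D^2=-\Delta_{\rm rel}+c\sum_jk_j\Big(\frac{\ell_j}{k_j}-\frac{\ell}{k}\Big)^2+\sum_jD_j^2 .\tag{16}$$

The middle term is either zero or bounded below by a positive constant. It can vanish only if $\kappa$ divides every $k_j$. So $D^2\ge c$ whenever $s>g$.

Bounds on the limit spaces can be transferred to $X_k$. Ricci-flatness gives volume doubling. Hence there are Lipschitz functions $\chi_i$, supported in balls of radius $L$ with bounded overlap, such that $\sum\chi_i^2=1$ and

$$\sum_i\|D(\chi_i\psi)\|^2\le\|D\psi\|^2+CL^{-2}\|\psi\|^2 .\tag{17}$$

Fix $L$ large. Along a sequence of such balls, replacing $D$ by its limit changes $\|D\phi\|$ by $o(1)(\|D\phi\|+\|\phi\|)$.

For the first application, define

$$b=\min_{q_1,\dots,q_g\in\mathbb R^3}\ \sigma\big[\min_j|y-q_j|\big].$$

This function is bounded below by a positive constant and is Lipschitz by (8). It diverges along a sequence exactly when $s>g$. Therefore there is a $b_0$ such that

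$$\|\psi\|\le C\|D\psi\|\qquad\text{if }\operatorname{supp}\psi\subset\{b\ge b_0\}.\tag{18}$$

For $g=1$ the set $\{b\le b_0\}$ is compact, so zero is not in the essential spectrum. I will finish that case in §2.9. Until then $g>1$.

### 2.5 The Free Region

Define

$$\delta=\min\Big\{\int|y-q|\,\sigma'\ :\ q\in\mathbb R^3,\ \ 0\le\sigma'\le\sigma,\ \ \int\sigma'=\kappa+\tfrac12\Big\},$$

$$E(\psi)=\|D\psi\|^2+\|\psi/\delta\|^2 .$$

By (8), $\sigma$ moves with bounded speed in the transportation metric, so $\delta$ is Lipschitz. Also $c\le\delta\le Cr$. If $\delta\le\Lambda$ along a sequence, then some limit cluster has $k_j>\kappa$ and $\delta_j\le\Lambda$, where $\delta_j$ is the same function on $X_{k_j}$.

The *free region* is $G_\varepsilon=\{b\le\varepsilon\delta\}$, with $\varepsilon$ small. On it $\delta\ge c/\varepsilon$. From here on, $o(1)$ denotes a quantity tending to zero uniformly as $\varepsilon\to0$.

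In $G_\varepsilon$ the set $Z$ lies within $Cb$ of the minimizing points $q_1,\dots,q_g$. No ball of radius $\delta/2\kappa$ has mass as large as $\kappa+\frac12$. Cluster charges are integers with sum $g\kappa$, so each $q_j$ carries charge exactly $\kappa$, and the least separation of the $q_j$ is comparable to $\delta$.

Take disjointly supported cutoffs $\zeta_j$ of scale $c\delta$, equal to one around $q_j$. Keeping them fixed on a unit ball of $X_k$, set

$$y_j=q_j+\sigma[\zeta_j(y-q_j)]/\sigma[\zeta_j].$$

The second derivatives of these test functions are supported where $\rho\sim\delta$, so (9) gives $|\operatorname{Hess}y_j|\le C\delta^{-3/2}$. Different cutoffs change $y_j$ and $dy_j$ by $O(e^{-c\delta})$. A partition of unity therefore produces global functions with the same bound, on the finite cover where the $g$ groups are ordered. I lift forms to this cover when necessary.

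Let $x^a$, for $a=1,\dots,n=3(g-1)$, be orthonormal relative coordinates for the metric $\kappa\sum|dy_j|^2$. By (8) and §2.3, the $dx^a$ are orthonormal up to $o(1)$. Multiplying by the inverse square root of their Gram matrix gives orthonormal forms $e^a$, and

$$\begin{gathered}e^a=dx^a+o(1),\qquad |\nabla e^a|+|\nabla dx^a|\le C\delta^{-3/2},\\ |x|=(1+o(1))\,r,\qquad df=x^ae^a+o(1)\,r.\end{gathered}\tag{19}$$

The second line follows from (8) and the localization of $\sigma$ and $J$.

Forms can be cut off to this region at small cost. *For each $\varepsilon$ there is a Lipschitz function $0\le\chi\le1$, supported in $G_\varepsilon$, such that*

$$\big\||d\chi|\psi\big\|^2\le\varepsilon E(\psi),\qquad\|(1-\chi)\psi\|^2\le C_\varepsilon E(\psi).\tag{20}$$

Let $\vartheta$ increase smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. The function $\vartheta(4b/\varepsilon\delta)\,\vartheta(b/b_0)$ has gradient at most $C_\varepsilon/\delta$. Apply (18) to its product with $\psi$. Since $\delta\le C_\varepsilon$ where $\varepsilon\delta/2\le b\le2b_0$, we obtain

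$$\int_{b\ge\varepsilon\delta/2}|\psi|^2\le C_\varepsilon E(\psi).$$

Now put $\chi=\big(1-\vartheta(2b/\varepsilon\delta)\big)\,\vartheta(\log\delta/\log\Lambda)$. Then

$$|d\chi|\le \frac{C}{\delta\log\Lambda}+\frac{C_\varepsilon}{\Lambda}\,1_{b\ge\varepsilon\delta/2},$$

and $\chi=1$ where $b\le\varepsilon\delta/2$ and $\delta\ge\Lambda^2$. Taking $\Lambda$ large proves (20).

### 2.6 Kinetic Energy

For a one-form $v$ let $\gamma(v)=v\wedge{}-\iota_v$. Put $\gamma_a=\gamma(e^a)$, let $V_a$ be the vector field dual to $e^a$, and let $\nabla_a$ now denote the derivative along $V_a$. Define $D_\perp=D-\sum\gamma_a\nabla_a$. *For $\phi$ compactly supported in $G_\varepsilon$,*

$$\|D\phi\|^2=\sum_a\|\nabla_a\phi\|^2+\|D_\perp\phi\|^2+o(1)E(\phi).\tag{21}$$

The curvature inside a cluster is not small, so I use Lie derivatives in place of the Weitzenböck formula. Write $\approx$ for equality up to

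$$C\int\delta^{-3/2}|\phi|\Big(|d\phi|+|d^*\phi|+\sum_a|\nabla_a\phi|+\delta^{-3/2}|\phi|\Big).$$

The Lie derivative $\mathcal L_a=\{d,\iota_{V_a}\}$ commutes with $d$, and its adjoint commutes with $d^*$. Up to multiplication operators of size $O(\delta^{-3/2})$,

$$\mathcal L_a=-\mathcal L_a^*=\nabla_a,\qquad \{d,\gamma_a\}=\{d^*,\gamma_a\}=-\nabla_a,\qquad[\nabla_a,\gamma_{a'}]=0 .$$

With $\phi'=\gamma_a\phi$ and no sum on $a$, it follows that

$$\langle d\phi,\nabla_a\phi'\rangle\approx-\langle d\phi,\mathcal L_a^*\phi'\rangle=-\langle\mathcal L_a\phi,d^*\phi'\rangle\approx-\langle\nabla_a\phi,d^*\phi'\rangle,$$

$$\langle d^*\phi,\nabla_a\phi'\rangle\approx\langle d^*\phi,\mathcal L_a\phi'\rangle=\langle\mathcal L_a^*\phi,d\phi'\rangle\approx-\langle\nabla_a\phi,d\phi'\rangle .$$

Add these and use $D\phi'=-\gamma_aD\phi-2\nabla_a\phi+O(\delta^{-3/2})\phi$. The result is

$$\operatorname{Re}\langle D\phi,\gamma_a\nabla_a\phi\rangle\approx\|\nabla_a\phi\|^2 .$$

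For $a\ne a'$, put $\Gamma=\gamma_{a'}\gamma_a$ and $V=[V_a,V_{a'}]=O(\delta^{-3/2})$. Then

$$2\operatorname{Re}\langle\gamma_a\nabla_a\phi,\gamma_{a'}\nabla_{a'}\phi\rangle\approx\langle[\mathcal L_a,\mathcal L_{a'}]\phi,\Gamma\phi\rangle=\langle\iota_V\phi,d^*\Gamma\phi\rangle+\langle\iota_Vd\phi,\Gamma\phi\rangle\approx0 .$$

Expanding the square gives $\|D_\perp\phi\|^2\approx\|D\phi\|^2-\sum\|\nabla_a\phi\|^2$. Since $\delta^{-3/2}=o(1)/\delta$, the error is $o(1)\big(E(\phi)+\sum\|\nabla_a\phi\|^2\big)$, and (21) follows.

### 2.7 A Hardy Inequality

I prove (B) by induction on $g$ at fixed $\ell/k$. Assume it for all smaller common factors greater than one; for $g=2$ nothing is assumed. *Then there is a compact set $K$ such that*

$$E(\psi)\le C\|D\psi\|^2+C\int_K|\psi|^2 .\tag{22}$$

For a vector field $U=U^aV_a$, expanding $\sum\|(\nabla_a+U^a)\phi\|^2\ge0$ gives

$$\sum_a\|\nabla_a\phi\|^2\ge\int(\operatorname{div}U-|U|^2)|\phi|^2 .$$

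Let $x'$ be the orthogonal projection of $x$ on the three-dimensional space describing $y_i-y_j$, and take $U=x'/2|x'|^2$. By (19), the bracket is $1/4|x'|^2+o(1)/\delta^2$. Sum over pairs and use (21). This gives $\|\phi/\delta\|\le C\|D\phi\|$ for $\phi$ supported in $G_\varepsilon$.

Apply this to $\chi\psi$. By (20), choosing first $\varepsilon$ small and then $\Lambda$ large,

$$E(\psi)\le C\|D\psi\|^2+C\int_{\delta\le\Lambda}|\psi|^2 .\tag{23}$$

On any limit space $Y$ with $s\ge2$ we have

$$\sum_{k_j>\kappa}\|\phi/\delta_j\|^2\le C\|D\phi\|^2 .$$

In a sector of (16) with positive middle term this is immediate. In the remaining sector, if there is one, it is the induction hypothesis for each factor. There are only finitely many spaces $Y$. So for $\phi$ supported in a ball of radius $2L$ sufficiently far out in $X_k$,

$$\int_{\delta\le\Lambda}|\phi|^2\le C\|D\phi\|^2+L^{-2}\|\phi\|^2,$$

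with $C$ independent of $L$.

For $L\ge\Lambda$, cover $\{\delta\le\Lambda\}$ by balls of radius $L$ centred in that set, whose doubles have bounded overlap. The doubles lie in $\{\delta\le CL\}$. Cutting off and summing,

$$\int_{\delta\le\Lambda}|\psi|^2\le C\|D\psi\|^2+CL^{-2}\int_{\delta\le CL}|\psi|^2+\int_{K_L}|\psi|^2$$

with $K_L$ compact. The sum of $L^{-2}1_{\delta\le CL}$ over all dyadic $L$ is at most $C\delta^{-2}$. Averaging over sufficiently many dyadic values therefore makes the middle term an arbitrarily small multiple of $E(\psi)$. Absorbing it in (23) proves (22).

### 2.8 Zero Modes

Suppose (2) fails in degree $p$. By (22) and Rellich's lemma, a normalized violating sequence subconverges in the norm $E^{1/2}$. Its limit is a nonzero $p$-form $\alpha$ with $d\alpha=d^*\alpha=0$. *Such a form is almost normalizable:*

$$r^{\lambda_0-1}\alpha\in L^2\qquad\text{for every }0<\lambda_0<1 .\tag{24}$$

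The argument is an integrated form of the refined Kato inequality. Put $\lambda(r)=\lambda_0\big(1-\vartheta(\log r/\log T)\big)$. Let $W(r)$ solve $rW'=\lambda W$, with $W=r^{\lambda_0}$ for $r\le T$. This weight is bounded, so our inequalities apply to $u=W\alpha$. Since $Du=\lambda\gamma(dr)u/r$, (22) gives

$$E(u)\le C\|u/r\|^2+C$$

uniformly in $T$.

Let $\phi=\chi u$ and $\nu=x^ae^a/|x|$. By (19) and (20), $D\phi=\lambda\gamma(\nu)\phi/r$ up to a term of squared norm $o(1)E(u)$. The form $D\phi-\gamma(\nu)\nabla_\nu\phi$ is the sum of $D_\perp\phi$ and $n-1$ angular derivative terms. Cauchy–Schwarz and (21) therefore give

$$\|\lambda\phi/r\|^2\ge\|\nabla_\nu\phi\|^2+\frac1n\|\nabla_\nu\phi-\lambda\phi/r\|^2-o(1)E(u).$$

Now $\operatorname{div}\nu=(n-1)/r+o(1)/\delta$ and $|r\lambda'|\le C/\log T$. Put $n_0=(n-2)/2$, and take $T\ge e^{1/\varepsilon}$. Integration by parts shows that $\nabla_\nu\phi+n_0\phi/r$ has real inner product $o(1)E(u)$ with both $\phi/r$ and $\lambda\phi/r$. Hence

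$$\int\Big(n_0^2+\frac{(n_0+\lambda)^2}{n}-\lambda^2\Big)\frac{|\phi|^2}{r^2}\le o(1)E(u).$$

For $n=3$ the bracket is $(1-\lambda)(1+2\lambda)/3\ge(1-\lambda_0)/3$. For $n\ge6$ it exceeds $3$. Splitting $(1-\chi)u$ at $r=\Lambda$ and using (20), we find

$$\|u/r\|^2\le\big(o(1)+C_\varepsilon\Lambda^{-2}\big)E(u)+C_\Lambda .$$

Choose $\varepsilon$ small and then $\Lambda$ large. This bounds $\|u/r\|$ independently of $T$, which proves (24).

Define $H(t)=\|e^{-tf}\alpha\|^2$, so that $-H'(t)=\|re^{-tf}\alpha\|^2$. By (24), $H$ grows more slowly than any positive power of $1/t$ as $t\to0$. *It follows that $\alpha=0$ if*

$$H(t)\le-C\,t\,H'(t)\qquad\text{for all small }t>0,\tag{25}$$

because otherwise (25) would force $H\ge c\,t^{-1/C}$.

Outside the middle degree, (25) follows from the argument of Gromov, Jost and Zuo [17] used in ref. [3]. By Hodge duality take $p<2k-2$, so that $|\omega\wedge\alpha|\ge c|\alpha|$. The Kähler identities give $\|D(\omega\wedge\psi)\|\le C\|D\psi\|$, so $\omega\wedge\alpha$ is coclosed. Thus

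$$\|e^{-tf}\omega\wedge\alpha\|^2=\langle d(\eta\wedge\alpha),e^{-2tf}\omega\wedge\alpha\rangle=2t\,\langle\eta\wedge\alpha,e^{-2tf}\iota_{df}(\omega\wedge\alpha)\rangle .$$

Both $|\eta|$ and $|df|$ are at most $Cr$, which gives (25). *So (2) holds in every degree except possibly $2k-2$.*

### 2.9 A Weak Harmonic Trap

In this subsection $g$ is arbitrary. For $t>0$ put

$$d_t=e^{-tf}de^{tf},\qquad D_t=d_t+d_t^*=D+t\hat\gamma(df),\qquad\hat\gamma(v)=v\wedge{}+\iota_v .$$

The operator $D_t$ is essentially self-adjoint by completeness. By (12),

$$\|D_t\psi\|^2=\|D\psi\|^2+t^2\big\||df|\psi\big\|^2+O(t)\|\psi\|^2 .\tag{26}$$

Since $|df|\to\infty$, the resolvent is compact and $d_t$ has a Hodge decomposition.

The homotopy of §2.3 shows that every cohomology class has a representative of size $O(e^{Cr})$. It also shows that an exact form of this size has a primitive of exponential growth. Volume growth is polynomial, so such forms become square integrable when multiplied by $e^{-tf}$. In particular (5) implies that *$D_t$ has a nonzero zero mode of degree $2(k-g)$.*

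Suppose that, for all small $t$,

$$\|D_t\psi\|^2\ge c\,t\|\psi\|^2\qquad\text{in degree }2k-3.\tag{27}$$

*Then every exact, coclosed form $\alpha$ of degree $2k-2$ satisfying (24) vanishes.*

Indeed, elliptic estimates give $|\alpha|\le Cr$, so $e^{-tf}\alpha=d_t\beta$ with $\beta\in L^2$. Choose $\beta$ of least norm. Then $d_t^*\beta=0$, and (27) gives $\|\beta\|^2\le CH/t$. Therefore

$$H=\langle\beta,d_t^*(e^{-tf}\alpha)\rangle=2t\langle\beta,e^{-tf}\iota_{df}\alpha\rangle\le C\big(-tHH'\big)^{1/2},$$

which is (25).

For $g=1$, §2.4 and (V) give $D^2\ge c$ in degree $2k-3$, so (27) follows from (26). The $L^2$ harmonic forms thus inject into $H^{2k-2}=\mathbb C$. With the existence statement in (IV), *this proves (A) for every $k$.*

For $g>1$, every closed form of degree $2k-2$ is exact by (5). The induction for (B) is therefore complete once (27) is established.

### 2.10 Ground States of the Trap

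Let $g>1$. Call a sequence of compactly supported unit forms *null* if $t\to0$ and $\|D_t\psi\|^2=o(t)$. A failure of (27) gives a null sequence of degree $2k-3$.

Consider a null sequence of any degree other than $2k-2$. By (26), and by (2) in that degree,

$$E(\psi)=O(t),\qquad\|r\psi\|^2=O(1/t).$$

Let $\varepsilon\to0$ so slowly that $C_\varepsilon t\to0$ in (20). Then $\phi=\chi\psi$ has norm tending to one, obeys the same two bounds, and has $\|D_t\phi\|^2=o(t)$.

By (19), replacing $df$ by $x^ae^a$ changes $D_t\phi$ by $o(\sqrt t)$ in norm. Let $N=\sum e^a\wedge\iota_{V_a}$ count the factors $e^a$. Again by (19),

$$\{D,\hat\gamma(x^ae^a)\}=2N-n+o(1)\frac r\delta,\qquad\operatorname{div}(x^aV_a)=n+o(1)\frac r\delta .$$

The errors are harmless, since $\int(r/\delta)|\phi|^2\le\|r\phi\|\,\|\phi/\delta\|=O(1)$. Expand $\|D_t\phi\|^2$, use (21), and complete the square:

$$\sum_a\|(\nabla_a+tx^a)\phi\|^2+2t\langle N\phi,\phi\rangle=o(t).\tag{28}$$

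Along $G_\varepsilon$ with $\varepsilon\to0$, a limit space either has $s>g$, and hence a gap, or is the space $Y_0$ of $g$ clusters of charge $\kappa$. On $Y_0$ let $\Omega$ be the product of the $g$ unit harmonic forms given by (A). Its degree is $2(k-g)$. Let $\Pi$ project onto products of $\Omega$ with forms in the flat directions, in the sector $\ell_j=\ell/g$. This projection commutes with $N$. By (A) and (16), forms on $Y_0$ obey

$$\|(1-\Pi)\phi\|^2+\|\nabla_{\rm rel}\Pi\phi\|^2\le C\|D\phi\|^2 .\tag{29}$$

A form of degree $2k-3$ in the range of $\Pi$ has degree $2g-3$ in the flat directions. Only $g-1$ of these directions are phases. If $g\ge3$ it must contain an $e^a$, so in this degree

$$\|\phi\|^2\le C\big(\|D\phi\|^2+\langle N\phi,\phi\rangle\big)$$

on every limit space. By (17) the same holds on $G_\varepsilon$ for small $\varepsilon$. This contradicts (28) and $\|D\phi\|^2=O(t)$. *Hence (27) holds for $g\ge3$.*

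### 2.11 Two Identical Dyons

For $g=2$ one candidate survives, the product of $\Omega$ with the one-form of relative phase. Exchange symmetry removes it.

Suppose $\phi$ comes from a null sequence of degree $2k-3$. The zero mode in §2.9 supplies a second null sequence $\phi'$ of degree $2k-4$, with the same $t$ and $\varepsilon$. Lift both to the double cover on which the clusters are ordered. There

$$x=\sqrt{\kappa/2}\,(y_1-y_2),\qquad \theta=I_1e^1$$

are odd under exchange, while $\phi$ and $\phi'$ are even. We have $|\nabla\theta|\le C\delta^{-3/2}$, and on $Y_0$ the form $\theta$ becomes the relative phase form.

Choose an even smooth bump function $\zeta\ge0$ on the unit ball of $\mathbb R^3$, with integral one. For a function $q$ on the cover, and $z\in\mathbb R^3$, put $[q](z)=\int\zeta(x-z)\,q$. Using pointwise inner products, define

$$P=[\,|\phi|^2],\qquad P'=[\,|\phi'|^2],\qquad Q=[\langle\phi,\theta\wedge\phi'\rangle].$$

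I will evaluate $\int(\sqrt{PP'}-|Q|)\,dz$ in two ways.

First consider distances of order $t^{-1/2}$. Let $W_a$ be the combinations of the $V_a$ with $W_ax^{a'}=\delta_a^{a'}$ exactly. Then $W_a=V_a+o(1)$, $\operatorname{div}W_a=O(\delta^{-3/2})$, and

$$\partial_a[q]=[W_aq+q\operatorname{div}W_a].$$

By (28) and the bounds on $\|r\phi\|$ and $\|\phi/\delta\|$, and likewise for $\phi'$, each of our three functions satisfies

$$\|(\partial_a+2tz^a)[q]\|_{L^1}=o(\sqrt t),\qquad\big\||z|\,[q]\big\|_{L^1}=O(t^{-1/2}).$$

The rescaled functions $t^{-3/2}[q](z/\sqrt t)$ are thus bounded in $W^{1,1}$ and have bounded first moments. They subconverge in $L^1$, and every limit is a multiple of $e^{-|z|^2}$. Both $P$ and $P'$ have integral tending to $2$, so their limits agree. But $Q$ is odd, so its limit is zero. Hence

$$\int\big(\sqrt{PP'}-|Q|\big)\,dz\longrightarrow2 .\tag{30}$$

Now consider bounded distances. Fix a large $L$. By (18), the squared norms of $\phi$ and $\phi'$ over $\{b\ge L\}$ are at most $CL^{-2}+o(1)$. Tile $\mathbb R^3$ by cubes of side $L$. For each cube choose a cutoff of gradient $O(1/L)$ which equals one where $x$ is in the doubled cube and $b\le L$. Let it vanish unless $x$ is in the tripled cube and $b\le2L$.

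The cubes that contribute recede to infinity. Any two sequences in the support of one cutoff have the same cluster positions up to bounded distance. By §2.3, that entire support is identified with part of a *single* copy of $Y_0$, with errors $o(1)$ uniform over the cubes.

On this copy, write the cut-off forms as

$$U(x)\,\theta\wedge\Omega+\text{remainder},\qquad U'(x)\,\Omega+\text{remainder},$$

by projecting onto the range of $\Pi$ and the kernel of $N$. Sum over the cubes. By (28) and (29), the squared norms of $\nabla U$, $\nabla U'$ and both remainders total at most $CL^{-2}+o(1)$.

Apply the Poincaré inequality on unit balls in $\mathbb R^3$. For each $z$, in the $L^2$ norm with weight $\zeta(x-z)$, the forms $\phi$ and $\phi'$ are then close to *constant* multiples of $\theta\wedge\Omega$ and $\Omega$. The squared errors have $z$-integral at most $CL^{-2}+o(1)$. For exact constant multiples one has $|Q|=\sqrt{PP'}$. Cauchy–Schwarz therefore gives

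$$\limsup\int\big(\sqrt{PP'}-|Q|\big)\,dz\le C/L .$$

For large $L$ this contradicts (30). So (27) holds for $g=2$ as well. This completes the induction for (B), and with (A) it proves (1). ∎

## 3. Discussion

Summing (1) over $\ell$, the $L^2$ harmonic forms on $\tilde X_k$ have total dimension $\varphi(k)$, Euler's function. The multiplets they describe are exactly the $SL(2,\mathbb Z)$ images of the $W$ boson with magnetic charge $k$.

This is a test that duality could have failed. Taub–NUT space is hyperkähler and has the same local geometry at infinity as $X_2$, yet it carries an exact $L^2$ harmonic form [3]. It describes two distinguishable monopoles, for which §2.11 has no counterpart. For $SU(2)$ the unwanted state is absent because the two constituents are identical.

The theorem is a statement about the moduli space. Its interpretation as a BPS spectrum uses Sen's semiclassical quantization, and in the heterotic string it concerns the monopoles of a spontaneously broken $SU(2)$. It does not address the duals of excited string states, the other question about the spectrum raised in ref. [1].
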